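\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title[Torsion forms of cones]{Analytic torsion forms and a higher Cheeger--M\"uller theorem for families with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

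\begin{abstract}
We construct the Bismut--Lott analytic torsion form of a family of compact spaces with isolated conical singularities, for any flat vector bundle on the regular part and with no Witt condition. We prove a local index theorem for the flat bundle of intersection cohomology, and a Cheeger--M\"uller theorem in all positive degrees: the torsion form is the sum of a higher intersection torsion and of an anomaly form of the section of the cone. The anomaly tends to zero with the cone angle. It vanishes for oriented odd dimensional sections and unitary coefficients, while for round even dimensional spheres its component of degree $4k$ is a nonzero multiple of $\zeta(2k+1)$ times the Chern character.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $B$ be a closed manifold. A {\it smooth family} $Z$ is a smooth fibre bundle over $B$ with compact fibres, together with a flat complex vector bundle $F\to Z$, a horizontal distribution, a vertical metric and a Hermitian metric on $F$. The fibres need not be connected or orientable. Let $\E=\E(Z)$ be the bundle of the square integrable $F$-valued forms on the fibres, $h$ its scalar product and $N$ the degree operator. The exterior derivative of the total space is a flat superconnection $A=d+\nabla+i_T$ on $\E$, where $T$ is the curvature of the horizontal distribution. Let $A_t^*$ be its adjoint for $t^Nh$. Following Bismut and Lott \cite{BL}, put $f(x)=xe^{x^2}$ and
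\[
D_t=\tfrac12(A_t^*-A),\qquad \alpha_t=(2\pi i)^{\frac12}\varphi\Str f(D_t),\qquad \theta_t=\tfrac12\varphi\Str \big(Nf'(D_t)\big),
\]
where $\varphi$ multiplies $j$-forms by $(2\pi i)^{-j/2}$. For a graded flat Hermitian bundle $H$ of finite rank, with $A$ its connection, the form $\alpha_t$ is denoted by $f(H)$.

{\it Throughout the paper, odd forms on the base are taken in degrees $\geq3$, and even forms in degrees $\geq2$.} The component that we discard is the Ray--Singer torsion of a single fibre. When the fibres are closed, by \cite[Theorems 3.16, 3.21]{BL},
\begin{equation}\label{BL}
\alpha_t=\int_Z e(TZ)f(F)+O(\sqrt t),\qquad \theta_t=O(\sqrt t),\qquad t\to0,
\end{equation}
where $e(TZ)$ is the vertical Euler form. These estimates may be differentiated, since the left sides have differentiable asymptotic expansions. The {\it analytic torsion form} $\T(Z)=-\int_0^\infty\theta_t\,dt/t$ satisfies
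\[
d\T(Z)=\int_Ze(TZ)f(F)-f(H(Z)),
\]
where $H(Z)$ is the flat bundle of the fibrewise cohomology, with the $L^2$ metric. See \cite{Zhu} for fibres with boundary.

For a single space with conical singularities, analytic and intersection torsion were introduced by Dar \cite{Dar}, on the basis of the work of Cheeger \cite{Che1,Che2}. Hartmann and Spreafico \cite{HS1} computed the torsion of a finite cone; see also \cite{MV}. Up to homological and boundary terms, they found half the torsion of the section, plus a spectral series which appears only when the section is even dimensional. A gluing formula was proved by Lesch \cite{Les2}, and Cheeger--M\"uller theorems by Ludwig \cite{Lud}, by Hartmann and Spreafico \cite{HS2} and, for some wedge spaces, by Albin, Rochon and Sher \cite{ARS}. All these results are in degree zero. In positive degree, the gluing formula \cite{PZZ1,Yan} and the comparison with topological torsion \cite{PZZ2} are known for smooth fibres. As far as we know, torsion forms have not been constructed for conical fibres. The purpose of this work is to construct them and to compute them.

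\begin{defi}\label{cone}
Let $W$ be a smooth family with closed fibres of dimension $m\geq1$ and vertical metric $g$. Fix a smooth positive function $w$ on $(0,1]$, with $w(r)=r$ for $r\leq\frac14$ and $w(r)=1$ for $r\geq\frac12$. For $c>0$, the {\rm cone} $C_c$ is $(0,1]\times W$ with the metric
\[
dr^2+c^2w(r)^2g,
\]
the other data being pulled back from $W$. The {\rm suspension} $\Sigma_c$ is the double of $C_c$. We write $C=C_1$ and $\Sigma=\Sigma_1$. A {\rm family with conical singularities} is a union $X=M\cup_WC$, where $M$ is a smooth family with fibrewise boundary $W$ and product data near $W$.
\end{defi}

The product structure along $W$ is only a normalisation, see Remark \ref{nonprod}. We use absolute boundary conditions on $C$, and $(M,\partial M)$ denotes $M$ with relative ones.

\begin{rem}\label{ideal}
At the tip we use the ideal boundary conditions of Cheeger. If $m$ is odd, $d$ is the closure of its restriction to the smooth forms that vanish near the tip. If $m$ is even, we fix an orthogonal decomposition $H^{m/2}(W)=V_a\oplus V_r$ into flat subbundles, and we also admit the forms that near the tip are pulled back from a closed $\frac m2$-form with class in $V_a$. By \cite{Che1}, $H^q(C)$ is $H^q(W)$, $V_a$ or $0$, according to whether $q$ is less than, equal to or greater than $\frac m2$. The choices $V_a=0$ and $V_r=0$ are always possible, and for them $H(X)$ is the intersection cohomology with one of the two middle perversities.
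\end{rem}

\begin{theo}\label{t1}
For $Z=X$, $C_c$ or $\Sigma_c$, the forms $\alpha_t$ and $\theta_t$ are smooth, and they converge as $t\to0$ to forms $\alpha_0$ and $\theta_0$, with error $O(\sqrt t)$. The torsion form
\begin{equation}\label{defT}
\T(Z)=-\int_0^1(\theta_t-\theta_0)\frac{dt}t-\int_1^\infty\theta_t\frac{dt}t
\end{equation}
is well defined and smooth. The closed form $\Psi(W)=\frac12\alpha_0(\Sigma)$ depends only on the family $W$, and
\begin{equation}\label{index}
d\T(X)=\int_Me(TM)f(F)+\Psi(W)-f(H(X)).
\end{equation}
\end{theo}

We write $\beta\equiv\beta'$ if $\beta-\beta'$ is a uniform limit of exact forms. For smooth forms this means that $\beta-\beta'$ is exact. Let $N_W$ be the degree along $W$.

\begin{theo}\label{t2}
The limit
\[
\kappa(c)=-\frac12\lim_{t\to0}\varphi\Str\big(N_Wf'(D_t(\Sigma_c))\big)
\]
exists, does not depend on $w$, and is $O(c^\delta)$ as $c\to0$, for some $\delta>0$. Define the {\rm anomaly form} of $W$ by $\An(W)=\int_0^1\kappa(c)\,dc/c$. Then
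\[
\T(C)\equiv\frac12\T(W)+\An(W),\qquad \T(\Sigma)\equiv2\An(W).
\]
\end{theo}

Next, consider the exact sequence of flat bundles
\[
\HH:\quad\dots\to H^q(M,\partial M)\to H^q(X)\to H^q(C)\xrightarrow{\ \partial\ }H^{q+1}(M,\partial M)\to\dots
\]
with the $L^2$ metrics. Its finite dimensional torsion form \cite[Definition 2.20]{BL} satisfies $d\T(\HH)=f(H(M,\partial M))-f(H(X))+f(H(C))$. We define the {\it higher intersection torsion} by
\[
I\tau(X)=\T(M,\partial M)+\frac12\T(W)+\T(\HH).
\]
It involves only smooth families and the metric on $H(X)$, which plays the role of the Ray--Singer homology basis. Corollary \ref{IK} expresses it by Igusa--Klein torsion when $B$ is simply connected, $F$ is trivial and the fibres are oriented and odd dimensional. Our main result is the following.

\begin{theo}\label{t3}
For every family $X$ with conical singularities,
\[
\T(X)\equiv I\tau(X)+\An(W).
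\]
\end{theo}

There is no assumption on the parity of the dimension, on the spectrum or the cohomology of the section, or on the holonomy of $F$. We treat only isolated singularities with exact conical metrics.

Section \ref{s2} interprets the anomaly, and the remaining sections contain the proofs. We do not construct a heat kernel on the cone: the small time limit is deduced from \eqref{BL} by a variant of the scaling argument of Cheeger \cite{Che2}. The idea of closing the cone angle comes from the work of Bismut and Cheeger on eta forms \cite{BC}, and Lemma \ref{unif} is an adiabatic estimate of the kind proved by Ma \cite{Ma}. The gluing argument adapts to families a deformation due to Vishik \cite{Vis} and Lesch \cite{Les2}.

\section{A geometric interpretation of the anomaly form}\label{s2}

In this section we use the three theorems, and the gluing formula of Proposition \ref{glue}.

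\begin{rem}
Replacing $g$ by $c^2g$ replaces $\An(W)$ by $\int_0^c\kappa(s)\,ds/s=O(c^\delta)$. Thus analytic and intersection torsion agree in the limit of zero cone angle. This was suggested by the series in \cite[Theorem 1.1]{HS1}. Its terms have the form $\log\frac{\mu+a}{\mu-a}$, with $\mu^2=\lambda+a^2$ and $\lambda$ an eigenvalue of the section. For the metric $c^2g$ such a term equals $2\,{\rm arsinh}(ca/\sqrt\lambda)$, which vanishes at $c=0$.
\end{rem}

The odd dimensional formula of \cite{HS1} extends to all positive degrees.

\begin{corol}\label{odd}
If $m$ is odd, the fibres of $W$ are oriented and the metric of $F|_W$ is parallel, then $\Psi(W)=0$ and $\An(W)=0$. Hence $\T(C)\equiv\frac12\T(W)$ and $\T(X)\equiv I\tau(X)$.
\end{corol}

\begin{proof}
For $m$ odd the minimal and maximal extensions of $d$ coincide \cite{Che1}, so the Hodge star of $\Sigma_c$ maps $\Dom d$ onto $\Dom d^*$. As in the smooth case \cite[Section III]{BL}, the wedge pairing then identifies $(\E,A,h)$ with its antidual, shifted by the even number $m+1$. Passing to the antidual exchanges $A$ and $A^*$, and so changes the sign of $\alpha_t$. Therefore $\alpha_t(\Sigma_c)=0$, also when $c$ is treated as a coordinate on the base. By \eqref{dc} below, $\kappa=0$.
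\end{proof}

For metrics $h^0,h^1$ on a graded flat bundle $H$, let $\tilde f(H;h^0,h^1)$ be the integral of $f(H)$ along a path of metrics from $h^0$ to $h^1$. It is well defined up to exact forms. If $B$ is simply connected, $H(Z)$ has a parallel metric $h^0$. With $h$ the $L^2$ metric, we then put
\[
\hat\T(Z)=\T(Z)+\tilde f(H(Z);h^0,h),\qquad \hat\An(W)=\An(W)+\tilde f(H(C);h^0,h).
\]

\begin{corol}\label{IK}
Let $B$ be simply connected, $F$ the trivial Hermitian line bundle, $m$ even and the fibres oriented. Then $\hat\T(X)-\hat\An(W)$ defines a cohomology class, whose component of degree $4k$ is
\[
-\frac{(4k+1)!}{2^{4k+1}(2k)!\,(2\pi)^{2k}}\ \tau^{\rm IK}_{2k}(M\cup_WM),
\]
where $\tau^{\rm IK}$ is the Igusa--Klein torsion.
\end{corol}

\begin{proof}
The torsion form of $\HH$ for parallel metrics vanishes in positive degree. By \eqref{var}, Proposition \ref{glue} therefore says that $\hat\T$ is additive. Since $\T(W)=0$ by duality, we get $\hat\T(X)-\hat\An(W)\equiv\hat\T(M,\partial M)$. Cutting $Z=M\cup([0,1]\times W)\cup M$ twice, we get $\hat\T(Z)\equiv2\hat\T(M,\partial M)+\hat\T(W)$. By the main theorem of \cite{PZZ2}, for closed oriented fibres the class of $\hat\T$ in degree $4k$ is zero in even dimension, and is $-\frac{(4k+1)!}{2^{4k}(2k)!(2\pi)^{2k}}\tau^{\rm IK}_{2k}$ in odd dimension. Apply this to $W$ and to $Z$.
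\end{proof}

We now show that neither $\An$ nor $\Psi$ can be omitted.

\begin{corol}\label{sphere}
Let $E\to B$ be a Hermitian vector bundle with a unitary connection, $W$ the round unit sphere bundle of $E\oplus\R$, and $F$ the trivial Hermitian line bundle. In degree $4k$, the class of $\An(W)$ is $a_k\,\zeta(2k+1)\,{\rm ch}(E)^{[4k]}$, where $a_k\neq0$ depends only on $k$. If ${\rm ch}(E)^{[4k]}\neq0$, the class of $\T(\Sigma_c)$ in $H^{4k}(B;\R)$ takes a continuum of values as $c$ varies.
\end{corol}

\begin{proof}
For $c=1$ the tips are smooth points, and removing them does not change the domain of $d$. So $\Sigma$ is the sphere bundle of $E\oplus\mathbb C$, with fibres of constant volume. By Bunke \cite{Bun}, its torsion class in degree $4k$ is a nonzero universal multiple of $\zeta(2k+1){\rm ch}(E)^{[4k]}$, and it equals $2\An(W)$ by Theorem \ref{t2}. For every $c$ the horizontal transport is isometric, so $\alpha_t=0$ and $\T(\Sigma_c)$ is closed. Its class is that of $2\int_0^c\kappa(s)\,ds/s$, which is continuous in $c$ and tends to zero.
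\end{proof}

Thus the higher torsion class of a singular family is not an invariant of the underlying stratified bundle, in any degree $4k$.

\begin{corol}
For large even $m$ there are bundles $W$ of $m$-dimensional tori, with $F$ trivial, for which $\Psi(W)$ is not exact for any choice of the metric.
\end{corol}

\begin{proof}
Let $m=2l$ and $V_a=0$, and let $W$ be associated to a representation $\pi_1(B)\to SL(2l,\mathbb Z)$. By \eqref{half} and Lemma \ref{tors}, $\Psi(W)$ is cohomologous to $f(H(C))=\sum_{q<l}(-1)^qf(\Lambda^qH^1(W))$, where the exterior powers are taken ungraded. In degree $5$, $f$ is the transgression of the cubic trace polynomial, and transgression kills products of invariants. Expanding $\prod_j(1+xe^{y_j})$ modulo products of power sums, we find that $f(\Lambda^qH^1)=n_qf(H^1)$ in this degree, with $\sum n_qx^q=x(1-x)(1+x)^{2l-3}$. Hence
\[
\sum_{q<l}(-1)^qn_q=(-1)^{l-1}\left(\binom{2l-4}{l-2}-\binom{2l-4}{l-3}\right)\neq0.
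\]
The class $f(H^1)^{[5]}$ is a Borel class \cite[Section I]{BL}. By \cite{Bor}, for large $l$ it is nonzero for a suitable $B$ and a suitable representation.
\end{proof}

\section{Spectral properties of the superconnection}\label{s3}

In this section $Z$ is a family that may have conical tips, and boundary components with product data and absolute or relative conditions. The base is $B$, or its product with parameter intervals. We write $\|\cdot\|_p$ for the (quasi) norm of the Schatten class $\Sch_p$.

A local trivialisation of $Z$ is {\it admissible} if it does not involve the radial coordinate near the tips and on the collars, and if $F$ is trivialised by its flat connection. In such a trivialisation $(\E,d)$ is a fixed Hilbert complex. A graded scalar product $h$, equivalent to the $L^2$ product, is {\it admissible} if it is smooth in operator norm in every admissible trivialisation, also after pull back to another base. The $L^2$ product is admissible. For admissible $h$ we have, after conjugation by $t^{N/2}$,
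\begin{equation}\label{Dt}
D_t=\sqrt t\,V+K_t,\qquad V=\tfrac12(d^*-d),\qquad K_t=\tfrac12\omega+\tfrac1{2\sqrt t}(i_T^*-i_T).
\end{equation}
Here $\omega=h^{-1}\nabla h$, the operator $V$ is skew adjoint, and $K_t$ is bounded and of positive degree on the base. We write $K=K_1$.

Let $G$ be the inverse of $d:(\ker d)^\perp\to\im d$, extended by zero. The spectrum of $V$ is discrete and its counting function grows polynomially \cite{Che2,Les1}. Thus $d$ has closed range and finite dimensional cohomology, and $G\in\Sch_p$ for some integer $p$. These properties are unchanged by passing to an equivalent scalar product.

\begin{lem}\label{calc}
Let $V$ be an odd skew adjoint operator on a closed graded subspace of a Hilbert space, with orthogonal projection $\Pi$, and let $R_0=(2-V)^{-1}\Pi\in\Sch_p$. Let $K$ be odd, bounded and of positive degree on the base. Put $D=V+\Pi K\Pi$, and let $\psi$ be a polynomial times $e^{x^2}$.
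\begin{enumerate}
\item $\|\psi(D)\|_{1/2}$ is bounded by a polynomial in $\|R_0\|_p$ and $\|K\|$.
\item $\psi(D)\Pi\in\Sch_1$ is a locally Lipschitz function of $R_0\in\Sch_p$ and of $K$, with a constant bounded by such a polynomial. The subspace is allowed to vary.
\item If only $K$ varies, the variation of $\Str\psi(D)$ is $\Str(\delta K\,\psi'(D))$ for odd $\psi$, and zero for even $\psi$. In particular, for even $\psi$ the form $\Str\psi(D)$ has degree zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma$ be the boundary of the strip $|{\rm Re}\,\lambda|\leq1$. On $\Gamma$ the operator $R(\lambda)=(\lambda-V)^{-1}\Pi$ has norm at most one, and $(\lambda-D)^{-1}\Pi=\sum_jR(\lambda)(KR(\lambda))^j$ is a finite sum. For every $k$,
\[
\psi(D)=(2-D)^{-k}\frac1{2\pi i}\int_\Gamma(2-\lambda)^k\psi(\lambda)(\lambda-D)^{-1}d\lambda.
\]
Taking $k=2p$, H\"older's inequality gives (1). It also gives (2), since
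\[
R(\lambda)-R'(\lambda)=\big(1+(2-\lambda)R(\lambda)\big)(R_0-R_0')\big(1+(2-\lambda)R'(\lambda)\big).
\]
For (3), differentiate the resolvents and use the graded cyclicity of the supertrace.
\end{proof}

Consider $t^Nh$ as a scalar product over the product of the base with $(0,\infty)$. By (3), its odd form is
\[
\alpha=\alpha_t+\frac{dt}t\,\theta_t.
\]
Estimates of $\alpha$ refer to the two coefficients $\alpha_t$ and $\theta_t$. Likewise, on $C_c$ and $\Sigma_c$ the scalar product depends on $c$ through the factor $c^{m-2N_W}$. When $c$ is a coordinate on the base, this gives
\begin{equation}\label{dc}
i_{c\partial_c}\alpha_t=-\varphi\Str\big(N_Wf'(D_t)\big).
\end{equation}

\begin{lem}\label{closed}
The form $\alpha$ is smooth and closed, and its derivatives grow at most polynomially as $t\to0$. As $t\to\infty$, $\alpha_t=f(H(Z))+O(t^{-1/2})$ and $\theta_t=O(t^{-1/2})$, with all derivatives.
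\end{lem}

\begin{proof}
We work in an admissible trivialisation. The orthogonal projections $\Pi_{\ker}$ and $\Pi_{\im}$ onto the fixed subspaces $\ker d$ and $\im d$ depend smoothly on $h$. If $G_0$ is the operator $G$ of a fixed scalar product, then
\begin{equation}\label{green}
G=(1-\Pi_{\ker})G_0\Pi_{\im},
\end{equation}
so $G$ is smooth in $\Sch_p$. Let $\Pi=\Pi_{\ker}-\Pi_{\im}$ be the harmonic projection. The operator $J=2(G^*-G)$ inverts $V$ on $\ker\Pi$, and
\begin{equation}\label{res}
(\lambda-\sqrt t\,V)^{-1}=\lambda^{-1}\Pi+sJ(\lambda sJ-1)^{-1},\qquad s=t^{-1/2}.
\end{equation}
This is smooth in $\Sch_p$ up to $s=0$, and its derivatives are polynomially bounded in $s$ and in $\lambda\in\Gamma$. At $s=0$ we obtain the operator $\frac12\Pi\omega\Pi$, and $\Pi\omega\Pi$ is the form $\omega$ of the induced metric on $H(Z)$. Since even positive powers of this form have trace zero, we have all the statements except closedness.

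Call a section of $\E$ {\it regular} if it is smooth in every admissible trivialisation, after any change of base. Define regular sections of $\Dom d$ using the graph norm, and those of $\Dom d^*$ by passing to the antidual complex. Regular sections are dense in each fibre. Lie derivatives along the generators of admissible changes of trivialisation preserve regularity. So, by Cartan's formula, $A$ acts on the regular sections of $\Dom d$ with $A^2=0$, and similarly $A^*$ acts on those of $\Dom d^*$. For the ideal conditions we use here that a pulled back form of degree $\frac m2-1$ is, near the tip, in the minimal domain, as one sees by cutting it off. By \eqref{res}, the resolvent of $D=\frac12(A^*-A)$ maps regular sections of $\E$ to regular sections of both domains.

Let $u$ be a regular section of $\Dom d$, and $v=(\lambda-D)^{-1}u$. Then $y=Av-2u=A^*v-2\lambda v$ is regular in both domains, with $Ay=-2Au$ and $A^*y=-2\lambda(y+2\lambda v)$. Hence $(\lambda+D)y=Au-2\lambda^2v$, that is
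\[
A(\lambda-D)^{-1}-(\lambda+D)^{-1}A=2-2\lambda^2(\lambda^2-D^2)^{-1}.
\]
Integration against $f$ over $\Gamma$ gives $[A,f(D)]=-[D,f(D)]$, with graded commutators. Now $f(D)=RSR$, where $R=(2-D)^{-1}$ and $S\in\Sch_1$, and the products of $R$ with $d$ or $D$, on either side, are bounded. So the commutators of $f(D)$ with $d$, $i_T$ and $D$ have supertrace zero. Therefore the exterior derivative of $\Str f(D)$, which is $\Str[\nabla,f(D)]$, vanishes.
\end{proof}

\begin{lem}\label{tors}
Assume that $\alpha_t=\alpha_0+O(\sqrt t)$ and $\theta_t=\theta_0+O(\sqrt t)$, with all derivatives. Then \eqref{defT} defines a smooth form, and $d\T=\alpha_0-f(H(Z))$. If the assumption holds over $B\times[0,1]$ for a path $h^\sigma$ of scalar products, then
\begin{equation}\label{var}
\T(h^1)-\T(h^0)\equiv\int_0^1i_{\partial_\sigma}\alpha_0\,d\sigma-\tilde f(H(Z);h^0,h^1).
\end{equation}
\end{lem}

\begin{proof}
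Since $\alpha$ is closed, $t\partial_t\alpha_t=d\theta_t$. As $\alpha_t$ converges, $d\theta_0=0$, and integration in $t$ gives the first formula. Integrating this formula over $[0,1]$ gives the second.
\end{proof}

\begin{lem}\label{prod}
Let $L$ be a de Rham complex on a circle or a compact interval, with a scalar product depending on at most two parameters, including $t$, and not on $B$. Then $\alpha(L\otimes\E(W))=\chi(L)\,\alpha(W)$.
\end{lem}

\begin{proof}
The operator $D$ is the sum of the anticommuting operators of the factors, and $\Str e^{D^2}$ is the Euler characteristic by Lemma \ref{calc}(3). Hence $\alpha=\chi(L)\alpha(W)+\chi(\E(W))\alpha(L)$. The last term has degree one, and is discarded.
\end{proof}

In the same way, multiplying $h$ by a positive function on the base does not change $\alpha$. In particular, $t^Nh$ may be replaced by the $L^2$ product of the vertical metric divided by $t$.

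A {\it cutoff} is a smooth function on $Z$ that is horizontally constant, locally constant near the tips and the boundary, and self adjoint for $h$. Ours will be functions of a radial or collar coordinate, extended by constants. We write $Z\sim Z'$ if $Z'$ is obtained from $Z$ by cutting and pasting along such collars. Precisely, the two families are covered by finitely many open sets $U_i$, identified together with all their data; the forms on $U_i$ are orthogonal to those on its complement; and there are common cutoffs $\chi_i,\tilde\chi_i$ supported in $U_i$, with $\sum\chi_i^2=1$ and $\tilde\chi_i=1$ on the support of $\chi_i$.

\begin{lem}\label{loc}
If $Z\sim Z'$, then $\alpha(Z)-\alpha(Z')=O(t^\infty)$ as $t\to0$, with all derivatives. The uniform estimate depends only on bounds for $\|(2-V)^{-1}\|_p$, $\|K\|$ and the commutators of $V$ with the cutoffs.
\end{lem}

\begin{proof}
Fix $i$ and put $\chi=\chi_i$. Choose functions $\eta_1,\eta_2,\dots$ of $\tilde\chi_i$, supported in $U_i$, such that $\eta_1=1$ near the support of $\chi$ and $\eta_{j+1}=1$ near that of $\eta_j$. They commute with $K_t$, so $\beta_j=[D_t,\eta_j]=O(\sqrt t)$, and $\beta_{j+1}\eta_j=0$. Let $R$ and $R'$ be the resolvents of $D_t$ and $D'_t$ at $\lambda\in\Gamma$. Then
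\[
\chi(R-R')\chi=\chi R\beta_kR'\chi=\chi R\beta_kR'\beta_{k-1}R'\cdots\beta_1R'\chi.
\]
In the expansion of this product the number of factors $K_t$ is at most the dimension of the base. So its norm is $O(t^{k/2-\nu})$, with $\nu$ independent of $k$. Hence $S=\chi(f(D_t)-f(D_t'))\chi$ is $O(t^\infty)$ in norm. By Lemma \ref{calc}(1), $\|S\|_{1/2}$ grows polynomially, and $\|S\|_1^2\leq\|S\|\,\|S\|_{1/2}$. Summing over $i$ gives the uniform estimate. The derivatives are estimated by interpolation with the polynomial bounds of Lemma \ref{closed}.
\end{proof}

\section{Calculations I: the small time limit}\label{s4}

We prove Theorem \ref{t1}. In this section $c$ is a coordinate on the base, and the estimates are locally uniform in $c>0$. Let $W_c$ be $W$ with the metric $c^2g$. A {\it closed neck} is a smooth family $Y_c=S^1\times W$ with metric $dr^2+c^2v(r)^2g$, where $v>0$, the other data being pulled back from $W$.

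\begin{lem}\label{neck}
For a closed neck, $\alpha(Y_c)=O(\sqrt t)$.
\end{lem}

\begin{proof}
Identify the vertical tangent bundle isometrically with $\R\oplus(TW,g)$. Its connection is the direct sum connection plus $cv'(r)$ times a fixed one form on $W$, namely the form that sends a vertical vector $y$ to the infinitesimal rotation $\partial_r\wedge y$. So the Euler form is pulled back from $\R\times W$, by the map that sends $(c,r)$ to $cv'(r)$. Its integral over $S^1$ vanishes, and \eqref{BL} applies.
\end{proof}

For $a>1$, let $a\Sigma_c$ be $\Sigma_c$ with the metric multiplied by $a^2$. The two families agree near the two tips. Remove the same neighbourhoods of the tips from both, and join the two ends by the same warped cylinder. This gives closed necks $Y_c$ and $Y'_c$ with $a\Sigma_c\sqcup Y_c\sim\Sigma_c\sqcup Y_c'$. By Lemmas \ref{loc} and \ref{neck},
\begin{equation}\label{dyad}
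\alpha_{t/a^2}(\Sigma_c)-\alpha_t(\Sigma_c)=\alpha_t(Y_c')-\alpha_t(Y_c)+O(t^\infty)=O(\sqrt t),
\end{equation}
and the same holds for $\theta_t$. Taking $a=2$ and summing a geometric series, we see that $\ell(t)=\lim_j\alpha_{t/4^j}(\Sigma_c)$ exists and that $\alpha_t-\ell(t)=O(\sqrt t)$. By \eqref{dyad}, $\ell(t/a^2)=\ell(t)$ for every $a>1$, so $\ell$ is constant. The same argument applies to $\theta_t$ and to all derivatives. This proves the convergence for $\Sigma_c$.

Changing $w$ changes $\alpha(\Sigma_c)$ by the difference of two closed necks, up to $O(t^\infty)$. So the limits do not depend on $w$. By \eqref{dc}, $\kappa(c)=\frac12i_{c\partial_c}\alpha_0(\Sigma_c)$.

Let $I$ be an interval of length $\frac12$ with absolute conditions, and $S^1$ a circle of the same length. Then $C_c\sqcup C_c\sqcup(S^1\times W_c)\sim\Sigma_c\sqcup(I\times W_c)$, and Lemma \ref{prod} gives
\begin{equation}\label{half}
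2\alpha(C_c)=\alpha(\Sigma_c)+\alpha(W_c)+O(t^\infty).
\end{equation}
In the same way,
\[
2\alpha(M,\partial M)=\alpha(M\cup_WM)-\alpha(W)+O(t^\infty),\qquad
2\alpha(X)=\alpha(M\cup_WM)+\alpha(\Sigma)+O(t^\infty).
\]
By \eqref{BL}, Lemma \ref{tors} applies to all these families, and $\alpha_0(X)=\int_Me(TM)f(F)+\Psi(W)$. This completes the proof of Theorem \ref{t1}.

\begin{rem}\label{nonprod}
Suppose only that $X$ agrees with $C$ near the tips. Joining two copies of $X$ by the warped cylinder used above gives a smooth family $X'$ with $X\sqcup X\sqcup Y_1\sim X'\sqcup\Sigma$. Hence \eqref{index} holds with $\int_M$ replaced by $\int_X-\int_C$. By \eqref{var}, a deformation of the data away from the tips changes $\T(X)$ by the same explicit terms as for smooth fibres.
\end{rem}

\section{Calculations II: the limiting case of a thin cone}\label{s5}

We now let $c\to0$. For $Q=N$ or $N_W$, put $\theta^Q_t=\varphi\Str(Qf'(D_t))$, regarded as a form on $B$.

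\begin{lem}\label{thin}
Let $Z_c$ be any of the families of Section \ref{s4} with metric $dr^2+c^2v(r)^2g$. For some $p$, the norms $\|(2-V)^{-1}\|_p$ and $\|K\|$ are bounded for $0<c\leq1$. Moreover, for some $\nu$ and uniformly in $c$,
\[
\theta^Q_t(Z_c)=O\big(c^{1/2}(1+t^{-\nu})\big)\quad(t>0),\qquad\theta^Q_t(Z_c)=O(t^{-1/2})\quad(t\geq1).
\]
\end{lem}

\begin{proof}
The harmonic projection $\Pi_W$ and the operator $G_W$ of the section act on $\E(Z_c)$ and preserve $\Dom d$, with $dG_W+G_Wd=1-\Pi_W$. So the complex is the orthogonal sum of $\E'=\im\Pi_W$ and of the acyclic complex $\E''=\ker\Pi_W$. For the metric of $Z_c$ the norm of $G_W$ is $O(c)$, hence $\|G|_{\E''}\|=O(c)$. On the other hand, the scalar products for $c$ and for $1$ differ at most by a factor $c^{\pm m}$. If $G\in\Sch_{p_0}$ for $c=1$, then \eqref{green} gives $\|G\|_{p_0}=O(c^{-m})$. Interpolating, with $p=2(m+1)p_0$, we obtain
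\[
\|G|_{\E''}\|_p=O(c^{1/2}).
\]

Identify $\E(Z_c)$ with $\E(Z_1)$ by the isometry $c^{m/2-N_W}$. Then $V'=V|_{\E'}$ and $\omega$ are independent of $c$, and $i_T$ becomes $c\,i_T$. This gives the bounds on the norms and, by \eqref{res}, the second estimate. By Lemma \ref{calc}(2), up to the error in the first estimate, $\theta^Q_t$ is the corresponding form of $\sqrt t\,V'+\frac12\Pi_W\omega\Pi_W$.

Now $\E'$ is a sum of tensor products $L\otimes H$. Here $L$ is a weighted de Rham complex in the variable $r$, independent of $B$, and $H$ is one of the flat bundles $H^q(W)$ with $q\neq\frac m2$, $V_a$ or $V_r$. On each summand the square of the operator is $tV_L^2+\frac14\omega_H^2$, and $Q$ acts only on $L$, up to a constant. Since $\tr\omega_H^{2j}=0$ for $j>0$, the form vanishes in positive degree.
\end{proof}

The main point is that Lemma \ref{neck} is uniform in the angle.

\begin{lem}\label{unif}
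For a closed neck, $\theta^Q_t(Y_c)=O(\sqrt t)$ uniformly for $0<c\leq1$ and $0<t\leq1$.
\end{lem}

\begin{proof}
Put $\hbar=\sqrt t$ and $\rho=c/\hbar$, so that the rescaled metric is $\hbar^{-2}dr^2+\rho^2v^2g$. Let $D_W(s)$ be the operator of $W$ for the metric $s^2g$. On $L^2(S^1;\Lambda(dr)\otimes\E(W))$ we have
\[
D_t=D_W(\rho v(r))+\hbar P,\qquad P=\gamma\partial_r+\frac{v'}v\gamma'\Big(N_W-\frac m2\Big),
\]
where $\gamma$ and $\gamma'$ are constant odd endomorphisms of $\Lambda(dr)$, and $\gamma=\gamma^*$, $\gamma^2=\frac14$.

{\it Expansion in $\hbar$.} For an operator valued symbol $b(r,\xi)$, define $\Op(b)$ on Fourier modes by $\Op(b)(e^{i\mu r}u)=e^{i\mu r}b(r,\hbar\mu)u$. Put
\[
\sigma=D_W(\rho v)+i\xi\gamma,\qquad b_0=(\lambda-\sigma)^{-1},\qquad b_j=b_0Pb_{j-1}.
\]
Then, on trigonometric polynomials,
\begin{equation}\label{param}
(\lambda-D_t)^{-1}=\sum_{j<n}\hbar^j\Op(b_j)+\hbar^n(\lambda-D_t)^{-1}\Op(Pb_{n-1}).
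\end{equation}

The part of $\sigma$ of degree zero on $B$ is $\sigma_0=U+i\xi\gamma$, with $U=(\rho v)^{-1}V_W$, and $\sigma_0^2=U^2-\xi^2/4$. Let $R(\lambda)=(\lambda-\sigma_0)^{-1}$ and $\langle x\rangle=1+|x|$. For $\lambda\in\Gamma\cup\{2\}$ and $k>m$, the last identity and Weyl's law on $W$ give
\[
\|UR(\lambda)\|=O(\langle\lambda\rangle),\qquad\|R(\lambda)\|_k^k=O\big(\langle\lambda\rangle^k\langle\rho\rangle^m\langle\xi\rangle^{m-k}\big).
\]
Every derivative of $b_j$ in $(r,\xi)$ is a finite sum of products of bounded operators, of factors $UR(\lambda)$, and of at least $j+1$ further factors $R(\lambda)$. The bounded operators contribute $O(\langle\rho\rangle^{\dim B})$, because $\rho$ enters them only in positive degree on $B$.

Put $\nu=m+2\dim B$ and $n=\nu+2$. Then $Pb_{n-1}$ and its $r$-derivatives have trace norm $O(\langle\rho\rangle^{m+\dim B}\langle\xi\rangle^{-2})$, up to a power of $\langle\lambda\rangle$. Summing over the Fourier modes, the remainder in \eqref{param} contributes $O(\hbar^{n-1}\langle\rho\rangle^\nu)$ to $\theta^Q_t$.

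In the symbols $\frac1{2\pi i}\int_\Gamma f'(\lambda)b_j\,d\lambda$ and their derivatives, substitute
\[
R(\lambda)=\sum_{l<k}(2-\lambda)^lR(2)^{l+1}+(2-\lambda)^kR(\lambda)R(2)^k.
\]
The terms that are polynomial in $\lambda$ integrate to zero, and all the others contain $R(2)^k$. Since $k$ is arbitrary, these symbols are Schwartz functions of $\xi$ with values in $\Sch_1$, with seminorms $O(\langle\rho\rangle^\nu)$. Poisson summation now gives, for all $\rho>0$ and $\hbar\leq1$,
\begin{equation}\label{exp}
\theta^Q_t=\sum_{j<n}\hbar^{j-1}a_j(\rho)+O\big(\hbar^{n-1}\langle\rho\rangle^\nu\big),\qquad a_j(\rho)=O(\langle\rho\rangle^\nu).
\end{equation}
Here $2\pi a_j$ is the integral in $(r,\xi)$ of $\varphi\Str$ of $Q$ times the $j$-th symbol.

{\it The first two coefficients.} The operator $f'(\sigma)$ is a function of $D_W^2-\xi^2/4$, and acts trivially on $\Lambda(dr)$. So $\Str(N_Wf'(\sigma))=0$, while $\Str((N-N_W)f'(\sigma))$ is the supertrace of an even function of $D_W$. By Lemma \ref{calc}(3), $a_0=0$. The symbol $b_1$ is $v'(r)$ times a function of $v(r)$, $\xi$, $\lambda$ and $\rho$. Its integral over the circle vanishes, so $a_1=0$.

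{\it Conclusion.} Let $c=\rho\hbar\leq1$. Then the remainder in \eqref{exp} is $O(\hbar)$, and the lemma follows for $\rho\leq1$. For $\rho\geq1$ and $0<c\leq1$,
\[
\hbar^{-1}\theta^Q_t=\sum_{2\leq j<n}c^{j-2}\rho^{2-j}a_j(\rho)+O(1).
\]
The sum is a polynomial in $c$ of degree less than $n$. For each fixed $c$ it is bounded uniformly in $\rho\geq1$, by Lemma \ref{neck} and \eqref{dc}. By Lagrange interpolation at $n$ fixed values of $c$, it is bounded uniformly in $\rho\geq1$ and $0<c\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{thin}, the errors $O(t^\infty)$ in \eqref{dyad} and \eqref{half} are uniform for $0<c\leq1$, in the coframe $dt/t$, $dc/c$. By Lemma \ref{unif}, summing \eqref{dyad} now gives
\begin{equation}\label{un}
\theta^Q_t(\Sigma_c)=\theta^Q_0(\Sigma_c)+O(\sqrt t),\qquad\text{uniformly for }0<c\leq1,\ t\leq1.
\end{equation}
With Lemma \ref{thin}, $\theta^Q_0(\Sigma_c)=O(\sqrt t+c^{1/2}t^{-\nu})$ for every $t\leq1$. Choosing for $t$ a small power of $c$, we get $\theta^Q_0(\Sigma_c)=O(c^\delta)$. In particular $\kappa(c)=O(c^\delta)$.

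Put $E_c(t)=\theta_t(C_c)-\frac12\theta_{t/c^2}(W)$. By \eqref{half} and \eqref{un}, $E_c(t)-E_c(0)=O(\sqrt t)$ for $t\leq1$, uniformly in $c$, and $E_c(0)=O(c^\delta)$. By Lemmas \ref{closed} and \ref{thin}, $E_c(t)=O(t^{-1/2})$ uniformly for $t\geq1$, and $E_c(t)\to0$ as $c\to0$ for each $t$. Dominated convergence in \eqref{defT} gives
\[
\lim_{c\to0}\T(C_c)=\frac12\T(W),\qquad\text{and likewise}\qquad\lim_{c\to0}\T(\Sigma_c)=0,
\]
uniformly on $B$.

Finally, apply \eqref{var} between $c$ and $1$. By \eqref{half}, $i_{c\partial_c}\alpha_0(C_c)=\kappa(c)$. The harmonic forms lie in $\E'$, so in each degree the metric of the cohomology changes only by a power of $c$, and $\tilde f$ vanishes in positive degree. Hence
\[
\T(C)-\T(C_c)\equiv\int_c^1\kappa(s)\frac{ds}s,\qquad\T(\Sigma)-\T(\Sigma_c)\equiv2\int_c^1\kappa(s)\frac{ds}s.
\]
Letting $c\to0$ concludes the proof.
\end{proof}

\section{Decomposition of the torsion form}\label{s6}

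Theorem \ref{t3} follows from Theorem \ref{t2} and the next result.

\begin{prop}\label{glue}
We have $\T(X)\equiv\T(M,\partial M)+\T(C)+\T(\HH)$. The same holds if $C$ is replaced by a smooth family with product collars and absolute conditions, whose boundary contains $W$.
\end{prop}

\subsection{Deformation of the scalar product}
Let $[-2a,2a]\times W$ be a product collar in $X$, with coordinate $x$ positive on $C$, and let $\iota$ be the reflection in $x$. Let $\eta(x)$ be equal to $1$ near $0$ and supported in $|x|<a$. For $u\in\E(C)$, let $Su$ be equal to $u$ on $C$ and to $\eta\,\iota^*u$ on $M$. We identify $\E(M)\oplus\E(C)$ with $\E(X)$ by $(u_1,u_2)\mapsto u_1+Su_2$.

Extension by reflection preserves the domain of $d$, and the elements of $\Dom d$ that vanish on $C$ form the relative domain on $M$. So the domain of $d$ is the direct sum of the two domains, $\nabla$ and $i_T$ are diagonal, and
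\[
d=d_M\oplus d_C+b,\qquad bu_2=d\eta\wedge\iota^*u_2\in\E(M).
\]
The operator $b$ is bounded, and induces $\partial$ in cohomology.

Put $h^\ep=\ep^2h_M\oplus h_C$. We join the $L^2$ product $h$ of $X$ linearly to $h^1$, and then $h^1$ to $h^\ep$. All these scalar products are admissible. After rescaling $u_1$ by $\ep$, the complex with the scalar product $h^\ep$ becomes the orthogonal sum with differential $d_M\oplus d_C+\ep b$, and $K_t$ is independent of $\ep$.

Perform the same construction on the collar $X^0=M^0\cup C^0$, with absolute conditions at $x=\pm2a$. Even functions of $x$, extended by constants, are cutoffs along the whole path. Thus
\[
X\sqcup M^0\sqcup C^0\sim X^0\sqcup M\sqcup C,
\]
where $M$ and $M^0$ have relative conditions at $x=0$ and carry the constant factor $\ep^2$. By Lemma \ref{prod}, $\alpha(X^0)=\alpha(M^0)+\alpha(C^0)$. Hence, by Lemma \ref{loc},
\begin{equation}\label{small}
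\alpha(X)=\alpha(M,\partial M)+\alpha(C)+O(t^\infty)
\end{equation}
along the path. This includes the components in the direction of the path, and is uniform in $\ep\leq1$. By \eqref{var},
\begin{equation}\label{g1}
\T(X)\equiv\T(X,h^\ep)+\tilde f(H(X);h,h^\ep).
\end{equation}

\subsection{The contribution of the small eigenvalues}
Let $\theta^\ep_t$ be the form of $h^\ep$, and let $\theta^0_t=\theta_t(M,\partial M)+\theta_t(C)$. Let $\theta^\partial_\tau$ and $\T(\partial)$ be the forms of the finite dimensional complex $(H(M,\partial M)\oplus H(C),\partial)$. Note that $\theta^\partial_\tau=O(\min(\tau,\tau^{-1})^{1/2})$. We claim that
\begin{equation}\label{g2}
\lim_{\ep\to0}\T(X,h^\ep)=\T(M,\partial M)+\T(C)+\T(\partial).
\end{equation}
Putting $\tau=\ep^2t$, we must show that $\int_0^\infty(\theta^\ep_t-\theta^0_t-\theta^\partial_\tau)\,dt/t$ tends to zero.

For $t\leq1$ this follows from \eqref{small}, Lemma \ref{calc}(2) and dominated convergence. For $1\leq t\leq1/\ep$ the integrand is $O(\ep\sqrt t)$ by the same lemma, and the integral is $O(\sqrt\ep)$. For $t\geq1/\ep$ the term $\theta^0_t$ contributes $O(\sqrt\ep)$.

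It remains to compare $\theta^\ep_t$ and $\theta^\partial_\tau$ for $\tau\geq\ep$. The operator $V^\ep=V^0+\frac\ep2(b^*-b)$ is a bounded perturbation of $V^0$. So its spectral projection $\Pi_\ep$ for the eigenvalues near zero is smooth in $\ep$, and $V^\ep\Pi_\ep=\ep U_\ep$, with $U_\ep$ smooth and $U_0=\frac12(\partial^*-\partial)$. The kernel of $U_\ep$ on $\im\Pi_\ep$ has the rank of $H(X)$ for $\ep>0$, and also for $\ep=0$, by the exactness of $\HH$. Hence the projection onto this kernel is smooth up to $\ep=0$, and the other eigenvalues of $U_\ep$ stay away from zero. By \eqref{res}, we have in $\Sch_p$, uniformly in $\tau$,
\[
(2-\sqrt t\,V^\ep)^{-1}=(2-\sqrt\tau\,U_\ep)^{-1}\Pi_\ep+O(t^{-1/2})=(2-\sqrt\tau\,U_0)^{-1}\Pi_0+O(t^{-1/2}+\ep).
\]
Since $K_t=\frac12\omega+O(t^{-1/2})$, Lemma \ref{calc}(2) gives $\theta^\ep_t-\theta^\partial_\tau=O(\sqrt\ep)$ for $\tau\geq\ep$. It also shows that both terms are $O(\tau^{-1/2})$ for $\tau\geq1$. Use the first estimate for $\tau\leq1/\ep$ and the second for $\tau\geq1/\ep$. The integral is $O(\sqrt\ep\,|\log\ep|)$, and \eqref{g2} is proved.

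\subsection{The contribution of the cohomology}
Let $H'={\rm coker}\,\partial$ and $H''=\ker\partial$, with the metrics $h'$ and $h''$ induced from $H(M,\partial M)$ and $H(C)$. Split the exact sequence $0\to H'\to H(X)\to H''\to0$ orthogonally for $h$.

In the rescaled complex, the class $\ep^{-1}y'+y''$ is represented by $(y'+\ep z,y'')$, where $y'$ and $y''$ are harmonic, $(y',y'')\in\ker U_0$, and $z$ depends linearly on $y''$ and not on $\ep$. Its norm is that of the projection of this element onto $\ker U_\ep$. So, after rescaling $H'$ by $\ep$, the metric induced by $h^\ep$ converges smoothly to $h'\oplus h''$. The same rescaling multiplies the off diagonal part of the flat connection by $\ep$.

It follows that $h^\ep$ may be replaced by $\ep^2h'\oplus h''$ in the last term of \eqref{g1}, with an error that tends to zero. The resulting form converges smoothly as $\ep\to0$, because its derivative with respect to $\log\ep$ is smooth in $\ep$ and vanishes at $\ep=0$. By \eqref{g1} and \eqref{g2},
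\[
\T(X)-\T(M,\partial M)-\T(C)\equiv\T(\partial)+\lim_{\ep\to0}\tilde f(H(X);h,\ep^2h'\oplus h'').
\]

The right side is defined for any long exact sequence of flat Hermitian bundles. It is natural under pull back, depends smoothly on the data, and vanishes in positive degree when the sequence splits flatly and isometrically. Its differential is $f(H(M,\partial M))-f(H(X))+f(H(C))$. By \cite[Theorem A1.2]{BL}, these properties characterise $\T(\HH)$ up to exact forms. This proves Proposition \ref{glue}, and concludes the proof of Theorem \ref{t3}.

\end{document}
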